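\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{\bf Melvin-Morton formula for links and large colors}
\author{Claude}
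\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Melvin-Morton theorem recovers the Alexander polynomial of a knot
from a formal expansion of its colored Jones polynomial. We turn it into
an asymptotic formula for every simple Lie algebra and every link with
nonzero Alexander polynomial. The colors range over the Weyl alcove, away
from the zeros of that polynomial. The formula holds with an exponentially
small error wherever no non-abelian flat connection has the prescribed
meridians. It holds on average wherever none has the prescribed meridians
and longitudes. Both statements come from an exact identity: a
quantization of the Alexander polynomial, inserted in the link complement,
cancels the quantum invariant.
\end{abstract}

\section{Introduction}

The colored Jones polynomial $J_n(K,q)$ is the knot invariant attached to
the $n$-dimensional module of quantum $sl_2$, normalized here to be $1$ on
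the unknot. Put $h=q-1$ and $x=q^n$. The conjecture of Melvin and
Morton~\cite{MM} says that $J_n$ is a formal power series in $h$ and
$\log x$, and that
\begin{equation}\label{eq:MM}
J_n(K,q)=\frac1{\Delta(x)}+O(h),
\end{equation}
where $\Delta$ is the Alexander polynomial. It was proved, for all
semisimple Lie algebras, by Bar-Natan and Garoufalidis~\cite{BNG}.
Vaintrob~\cite{V} found a short proof which traces it to the supersymmetry
between $sl_2$ and $gl(1|1)$.

Formula~(\ref{eq:MM}) concerns knots and a formal neighborhood of $x=1$.
We remove both restrictions. Let $\g$ be a simple Lie algebra, $G$ its
simply connected complex group, and $G_c$ the compact form. Let
$T\subset B$ be a maximal torus and a Borel subgroup, $W$ the Weyl group,
and $\rho$ the Weyl vector. Short roots have square length $2$.

Let $L\subset S^3$ be an oriented zero-framed link with $m$ components,
group $\Gamma$, linking numbers $l_{ij}$, and Alexander polynomial
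$\Delta(t_1,\dots,t_m)\ne0$. For dominant weights
$\lambda=(\lambda_1,\dots,\lambda_m)$ let $\langle L_\lambda\rangle$ be the
Reshetikhin-Turaev invariant. Define $x\in T^m$ by
$x_i^\nu=q^{(\nu,\lambda_i+\rho)}$, write
$x^\alpha=(x_1^\alpha,\dots,x_m^\alpha)$, and put
$$
d(y)=\prod_{\alpha>0}(y^{\alpha/2}-y^{-\alpha/2}),\qquad
Z_\lambda=d(q^\rho)\langle L_\lambda\rangle,\qquad
\nabla_\g(x)=\prod_{\alpha>0}\nabla(x^\alpha).
$$
Here $\nabla$ is $\Delta$ if $m>1$ and $\Delta/(t^{1/2}-t^{-1/2})$ if
$m=1$, up to the usual sign and monomial in the $t_i^{1/2}$, which we fix
in~(\ref{eq:nabla}). For $w$ in $W'=W^{m-1}\times\{1\}$ set
$$
\epsilon_w(\lambda)=\operatorname{sgn}(w)\,
q^{\sum_{i<j}l_{ij}(w_i(\lambda_i+\rho),\,w_j(\lambda_j+\rho))}.
$$
All our denominators are collected in the $W^m$-invariant Laurent
polynomial
$$
\delta(x)=\prod_{\text{roots }\alpha}\Bigl(\prod_i(1-x_i^\alpha)
\prod_{w\in W^m}\Delta((wx)^\alpha)\Bigr).
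$$

Write $\ee(c)=\exp(2\pi\sqrt{-1}\,c)$ and specialize $q^c=\ee(c/r)$. The
integer $r$ is always divisible by the ratio of the square lengths of long
and short roots. Then $x=\ee(u)$ with $u_i=(\lambda_i+\rho)/r$. Let
$\Omega$ be the set of $u$ such that every $u_i$ lies in the open Weyl
alcove and $\delta(\ee(u))\ne0$. A homomorphism $\Gamma\to G_c$ {\em has
meridians} $u$ if it sends the $i$-th meridian to a conjugate of
$\ee(u_i)$ for each $i$. We use the same phrase for longitudes.

\begin{thm}\label{thm:main}
There is a series $\Phi=\sum_k\Phi_k(x)h^k$ with
$\Phi_k\in\C[T^m][1/\delta]$ and $\Phi_0=1/\nabla_\g$ such that the
remainders
$$
R_N(\lambda)=Z_\lambda-\sum_{w\in W'}\epsilon_w(\lambda)
\sum_{k<N}\Phi_k(wx)h^k
$$
have the following properties.

(i) Let $\Omega_0\subset\Omega$ be compact. Suppose that no non-abelian
homomorphism $\Gamma\to G_c$ has meridians in $\Omega_0$. Then there is
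a constant $C$ such that
$$
|R_N(\lambda)|\le C^{N+1}N!\,r^{-N}\qquad
\text{for all } N\ge0,\ r\ge C,\ u\in\Omega_0 .
$$
In particular, for $N=\lfloor r/C\rfloor$ the remainder is $O(e^{-cr})$
with $c>0$.

(ii) Let $\psi\in C_c^\infty(\Omega)$ and let $S$ be a smooth real function
on $\Omega$. Suppose that no non-abelian homomorphism $\Gamma\to G_c$ has
meridians $u\in\operatorname{supp}\psi$ and longitudes
$\operatorname{grad}S(u)$. Then for every $N$
$$
r^{-m\operatorname{rk}\g}\sum_\lambda\psi(u)\,\ee(-rS(u))\,R_N(\lambda)
=O(r^{-N}).
$$

(iii) If $L$ is a knot, the Taylor expansion of $\Phi/d(x)$ at $x=1$ is
the Melvin-Morton series of $\langle L_\lambda\rangle/\dim_qV_\lambda$.
\end{thm}

Part (iii) and the value of $\Phi_0$ give back~(\ref{eq:MM}). For a knot
and $S=0$, part (ii) says that the Melvin-Morton expansion holds in the
sense of distributions on all of $\Omega$, except at the meridians of
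non-abelian representations of the zero surgery. Neither hypothesis on
representations can be dropped (Remark~\ref{rem:sharp}). We do not compute
the contribution of non-abelian representations, and we do not claim that
it is nonzero for every link that has them.

On the formal side, Rozansky proved that the higher terms
of~(\ref{eq:MM}) are rational in $x$~\cite{R1}, and he constructed series
with leading term $1/\nabla$ for $sl_2$ and links~\cite{R2}. The shape of
the sum over $W'$ goes back to that work. Nagasaka~\cite{N} recently
derived the formal theorem for semisimple $\g$ from state sums. On the
analytic side, Garoufalidis and L\^e~\cite{GL} proved for knots and $sl_2$
that the series is asymptotic when $\log x$ lies in a small disc depending
on the knot. Charles and March\'e~\cite{CM} conjectured, again for knots
and $sl_2$, that non-abelian representations and zeros of $\Delta$ are
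the only obstructions. They treated the figure-eight knot and torus knots,
and the form of our hypotheses is taken from them.
Theorem~\ref{thm:main} goes beyond that conjecture in three ways: it covers
links, it covers every simple Lie algebra, and the error in (i) is
exponentially small.

The main step is algebraic. We construct a combination $s$ of ribbon graphs
in the link complement such that $L\cup s$ has the invariant
$\epsilon_1(\lambda)$ exactly, while the classical limit of $s$ at the
abelian representation $x$ is $\nabla_\g(x)$. Near the abelian
representations, the skein relations allow us to divide by $s$. Unitarity
then shows that nothing else contributes.

The construction of $s$ is a Lefschetz formula. It was suggested by the
quantum determinant formula of Huynh and L\^e~\cite{HL} and by the Koszul
proof of the quantum MacMahon theorem~\cite{PL}. It replaces the
inhomogeneous recurrences used in~\cite{CM}. The use of skein relations
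to constrain colored Jones polynomials is due to Frohman, Gelca and
LoFaro~\cite{FGL}. Formal expansions with inserted skeins appear in
Park's work~\cite{P}.

Section~2 sets up the skein algebra, and Section~3 isolates the abelian
representations. Section~4 contains the estimates that come from unitarity.
In Section~5 we deduce the theorem from two propositions. One is a
factorial bound, proved in Section~6. The other is the existence of $s$,
proved in Section~7.

\section{Quantum invariants and skeins}

We refer to~\cite{T} for ribbon graphs and to~\cite{BR,BFR} for quantum
groups and skein algebras. Choose a root of $q$ whose powers include
$q^{(\mu,\nu)/2}$ for all weights $\mu,\nu$. Let $\kk$ be the field of
complex rational functions of this root, and $O\subset\kk$ the local ring
at $1$. Its maximal ideal is generated by $h$.

Let $U$ be the simply connected quantum group over $\kk$. The element
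$K_\nu$ acts on weight $\mu$ by $q^{(\nu,\mu)/2}$. The coproducts of $E_i$
and $F_i$ are $E_i\otimes K_i+1\otimes E_i$ and
$F_i\otimes1+K_i^{-1}\otimes F_i$. The $R$-matrix is
\begin{equation}\label{eq:R}
R=q^{H\otimes H/2}\hat R,\qquad \hat R\equiv1\pmod h,
\end{equation}
where $\hat R$ is the canonical element of a nondegenerate pairing between
$U^+$ and $U^-$.

A {\em skein} is an $O$-linear combination of closed ribbon graphs. Edges
are colored by sums of tensor products of Weyl modules over $O$, and
coupons by morphisms over $O$. These modules split into Weyl modules, and
reduction modulo $h$ gives all $\g$-modules and their morphisms. For a
skein $a$ in the complement of $L$ put
$$
Z_\lambda(a)=d(q^\rho)\langle L_\lambda\cup a\rangle .
$$
The {\em symbol} of a skein is the function on representations of the
fundamental group obtained by setting $h=0$ and inserting holonomies on
the edges.

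Add arcs to $L$ to get a connected graph whose exterior is a handlebody,
called the lower handlebody. The regular neighborhood of the graph is the
upper handlebody. Let $\Sigma$ be their common boundary, of genus $g$. The
meridians and longitudes of $L$ can be drawn on $\Sigma$. Let $\cA$ be the
skein algebra of $\Sigma$ minus a disc, with $ab$ meaning $a$ above $b$.
The link exterior arises from this thickened surface by attaching $2$- and
$3$-handles, so every skein in it comes from $\cA$.

Pushing a graph onto a bouquet with one coupon gives the standard
description (see~\cite{BFR})
\begin{equation}\label{eq:A}
\cA\simeq\bigoplus_{\mu_1,\dots,\mu_{2g}}
\Hom\Bigl(\bigotimes_jV_{\mu_j}^*\otimes V_{\mu_j},O\Bigr),
\qquad \cA/h\cA\simeq\C[G^{2g}]^G .
\end{equation}
The second isomorphism is the symbol map.

\begin{lemma}\label{lem:gen}
(i) The $O$-algebra $\cA$ is finitely generated.

(ii) The kernel of $\C[G^{2g}]^G\to\C[\Hom(\Gamma,G)]^G$ is generated by
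the symbols of two finite sets $I_-,I_+\subset\cA$. The elements of $I_-$
vanish in the lower handlebody, and those of $I_+$ vanish in the complement
of $L$ in the upper one.
\end{lemma}

Here and below $\Hom(\Gamma,G)$ is regarded as a scheme.

\begin{proof}
(i) Let $V$ be the sum of the trivial and fundamental modules. The summands
of~(\ref{eq:A}) with all $V_{\mu_j}\subset V^{\otimes n}$ form the $n$-th
term of an algebra filtration by modules of finite rank. Modulo $h$ its
Rees algebra is finitely generated, by Hilbert's theorem on invariants.
Apply Nakayama's lemma in each degree.

(ii) The ideal of $\Hom(\Gamma,G)$ in $\C[G^{2g}]$ is generated by the
entries of $\phi_V(\gamma)-1$, where $\phi\in G^{2g}$ and $\gamma$ runs
over the attaching curves. Since $G$ is reductive, the invariants in this
ideal are spanned by the functions $\Tr_V(Y(\phi)(\phi_V(\gamma)-1))$, with
$Y:G^{2g}\to\operatorname{End}V$ equivariant. Such a function is the symbol
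of the difference of two graphs related by a slide over a $2$-handle.
Finitely many of these functions generate the ideal.
\end{proof}

Let $\cC$ be the localization of $O[T^m][1/\delta]$ at the elements
congruent to $1$ modulo $h$. Then $h$ lies in its Jacobson radical, and
$\cC/h\cC=\C[T^m][1/\delta]$. An element of $\cC$ can be evaluated when $x$
lies in a compact subset of $\{\delta\ne0\}$ and $h$ is small. Put
$\cS=\cC\otimes_O\cA$, and extend $Z_\lambda$ to $\cS$ by evaluating the
coefficients at $x=q^{\lambda+\rho}$.

The $i$-th meridian $y$, colored by $V$, multiplies $L_\lambda$ by the
character $\chi_V(x_i)$. Let $I_+'$ consist of $I_+$ and the elements
$y-\chi_V(x_i)$ with $V$ fundamental. Then $Z_\lambda$ vanishes on
$$
\cN=I_+'\cS+\cS I_- .
$$
The sum $\cJ=\cN+h\cS$ is a two-sided ideal, and
\begin{equation}\label{eq:SJ}
\cS/\cJ=\C[T^m][1/\delta]\otimes_{\C[T^m]^{W^m}}\C[\Hom(\Gamma,G)]^G .
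\end{equation}

Finally, let $\cB$ be any $O$-algebra that is commutative modulo $h$. For
$a\in\cB$ write $(a)=a\cB+h\cB=\cB a+h\cB$. Induction and the pigeonhole
principle give
\begin{equation}\label{eq:pow}
(a)^k=\sum_{j}h^ja^{k-j}\cB=\sum_{j}h^j\cB a^{k-j},\qquad
\Bigl(\sum_{i=1}^n(a_i)\Bigr)^{nk}\subset\sum_{i=1}^n(a_i)^k .
\end{equation}

\section{Abelian representations of the link group}

We regard $\delta$ as a function on $\Hom(\Gamma,G)$ through the meridians.
For $y\in T^m$ let $\phi_y:\Gamma\to T$ send the $i$-th meridian to $y_i$.
If $L$ is a knot, Sections~2--4 also hold with $\delta$ replaced by
$\delta_0=\prod_\alpha\Delta(x^\alpha)$. This variant is needed only for
part (iii) of the theorem.

\begin{lemma}\label{lem:ab}
In the part of $\Hom(\Gamma,G)$ where $\delta\ne0$, the abelian
representations form a smooth, open and closed subscheme.
\end{lemma}

\begin{proof}
Being abelian is a closed condition. If $\delta\ne0$, the meridians are
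regular semisimple, so an abelian representation is conjugate to some
$\phi_y$. The tangent space at $\phi_y$ is the space of cocycles
$Z^1(\Gamma,\g)$. The Cartan subalgebra contributes
$m\operatorname{rk}\g$ to its dimension. Each root space contributes $1$,
because a maximal minor of the Alexander matrix is nonzero at $y^\alpha$.
The total is the dimension of $G/T\times T^m$, which maps onto the abelian
representations with finite fibers. This proves smoothness and openness.

For a knot the abelian representations form a copy of $G$. If
$\delta_0\ne0$, no eigenvalue of the meridian on $\g$ is a zero of
$\Delta$. A cocycle is then determined by its value on the meridian, and
the same argument applies.
\end{proof}

The characteristic function of this subscheme is an invariant idempotent.
Multiply it and the complementary idempotent by a high power of $\delta$,
and lift the results to elements $e,f\in\cA$. Then the symbol of $ef$
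vanishes on $\Hom(\Gamma,G)$. Where $\delta\ne0$, the zeros of $e$ are
exactly the non-abelian representations. The abelian representations with
meridians conjugate to the $x_i$ are, up to conjugacy, the $\phi_{wx}$ with
$w\in W'$. So~(\ref{eq:SJ}) gives
\begin{equation}\label{eq:abpart}
\cS/(\cJ+f\cS)\simeq\prod_{w\in W'}\C[T^m][1/\delta],
\qquad a\mapsto\bigl(a(\phi_{wx})\bigr)_w .
\end{equation}

\begin{lemma}\label{lem:stable}
For fixed $N$, the submodule $\cN_N=\cN+h^N\cS+(f)^k$ of $\cS$ is the same
for all large $k$.
\end{lemma}

\begin{proof}
By~(\ref{eq:pow}) we have $\cJ^{nN}\subset\cN+h^N\cS$, where
$n=|I_+'|+|I_-|$. Modulo $\cJ$ the element $f$ is a unit times an
idempotent. Hence $(f)\subset(f)^k+\cJ$ for every $k$, and so
$(f)^{nN}\subset(f)^k+\cJ^{nN}$.
\end{proof}

\begin{lemma}\label{lem:expand}
Suppose that $b_1,\dots,b_l\in\cS$ span~(\ref{eq:abpart}) over $\cC$. For
every $a\in\cS$ there are $c_{jk}\in\C[T^m][1/\delta]$ such that, for all
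$N$,
$$
a-\sum_j\sum_{k<N}c_{jk}h^kb_j\in\cN_N .
$$
\end{lemma}

\begin{proof}
The hypothesis says that $\cS=\sum_j\C[T^m][1/\delta]\,b_j+\cN_1$.
Lemma~\ref{lem:stable} gives $\cN_N=\cN_{N+1}+h^N\cS$ and
$h^N\cN_1\subset\cN_{N+1}$. So the coefficients can be chosen one order at
a time.
\end{proof}

\section{Operators coming from the unitary TQFT}

At $q=\ee(1/r)$ the fusion category of $\g$ is a unitary modular category
(Wenzl~\cite{W}, for the Hermitian structure of Kirillov~\cite{K}). It
defines a unitary TQFT~\cite[Ch.~IV]{T}. Let $\cH_r$ be the Hilbert space
of $\Sigma$. Every $a\in\cA$ acts on $\cH_r$ for large $r$. The two
handlebodies give a vector $\omega$ and covectors $\omega_\lambda$, which
we scale so that
$$
Z_\lambda(a)=\omega_\lambda(a\omega),\qquad I_-\omega=0,\qquad
\omega_\lambda I_+'=0 .
$$
Doubling the handlebodies gives
$\|\omega\|\,\|\omega_\lambda\|=|d(q^\rho)|\,\mathcal D^g$, where
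$\mathcal D^2$ is the sum of the squares of the quantum dimensions. This is
bounded by a fixed power of $r$.

\begin{lemma}\label{lem:bdd}
Every $a\in\cA$ acts with norm bounded in $r$. For every loop $\gamma$ and
module $V$, the function $\chi_V(\phi(\gamma))$ is the symbol of a skein of
norm at most $\dim V$.
\end{lemma}

\begin{proof}
Slice a graph in $\Sigma\times[0,1]$ into braids and coupons, counting cups
and caps as coupons. Braids act unitarily. A coupon $c$ acts with norm at
most its $C^*$-norm, whose square is the spectral radius of $c^*c$. The
Hermitian structure is continuous at $q=1$, so this is bounded. For the
second claim, represent $\gamma$ by a cup, a braid and a cap. The norm is
then at most $\dim_qV\le\dim V$.
\end{proof}

\begin{lemma}\label{lem:inv}
Let $Q=\sum_j\eta_ja_j$ be a finite sum, where $a_j\in\cA$ and the $\eta_j$
are scalars converging along a sequence $r\to\infty$. If the limiting
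symbol of $Q$ has no zero on $G_c^{2g}$, then $Q^{-1}$ exists for large $r$
and is bounded.
\end{lemma}

\begin{proof}
Work in the Banach algebra of bounded sequences of operators modulo null
sequences. By~(\ref{eq:A}) the closure of the image of $\cA$ is
commutative, and each of its characters is evaluation at a completely
reducible representation $\phi$. By Lemma~\ref{lem:bdd} the traces of
$\phi$ in a faithful module are bounded. The trace form on the linear span
of the image of $\phi$ is nondegenerate, so the image is bounded, and
$\phi$ is conjugate into $G_c$. Thus no character vanishes on $Q$. By
Gelfand's theorem $Q$ is invertible modulo null sequences, which implies
the claim.
\end{proof}

For $a\in\cA$ let $\bar a\in\cA$ be any element whose symbol on $G_c^{2g}$
is the complex conjugate of that of $a$. We extend this notation to
combinations with scalar coefficients by conjugating the coefficients.

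We test $Z_\lambda$ against two kinds of sequences of functions
$\xi(\lambda)$, indexed by $r\to\infty$.
\begin{itemize}
\item A {\em single color}: $\xi$ is bounded and supported at one color,
whose point $u^r$ lies in the product of the open alcoves.
\item A {\em packet}: $\xi=\psi_r(u)\ee(-rS(u))$, where $\psi_r$ is
supported within $O(r^{-1/2})$ of a point $u^r$, and its derivatives of
order $j\ge0$ are $O(r^{j/2})$.
\end{itemize}
In both cases we require $u^r\to u^0$ with $\delta(\ee(u^0))\ne0$, and for
a packet $u^0\in\Omega$. We call $\xi$ {\em admissible} if no non-abelian
homomorphism $\Gamma\to G_c$ has meridians $u^0$ and, in the case of a
packet, longitudes $\operatorname{grad}S(u^0)$.

\begin{prop}\label{prop:small}
There is $C_0$, depending only on $L$ and $\g$, such that
$\sum_\lambda\xi(\lambda)Z_\lambda(a)=O(r^{C_0-N})$ for every admissible
$\xi$ and every $a\in\cN_N$.
\end{prop}

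\begin{proof}
Put $\omega_\xi=\sum\xi(\lambda)\omega_\lambda$, and choose $C_0$ so that
$\|\omega_\xi\|\,\|\omega\|=O(r^{C_0})$ for all $\xi$. This settles the
case $a\in\cN+h^N\cS$. Multiplication by an element of $\cC$ preserves both
kinds of test sequence. So it is enough to treat $a\in(f\cA+h\cA)^k$, where
by Lemma~\ref{lem:stable} we may take $k$ as large as we wish.

Let $y$ be the $i$-th meridian colored by a fundamental module $V$, and let
$\eta=\chi_V(\ee(u_i^r))$. For a single color, $\omega_\xi(y-\eta)=0$. For
a packet,
\begin{equation}\label{eq:packet}
\omega_\xi(y-\eta)=r^{-1/2}\omega_{\xi'},
\end{equation}
where $\xi'$ is another packet at $u^r$. Now let $y$ be the $i$-th
longitude colored by $V$. Away from the walls of the alcove,
$\omega_\lambda y=\sum_\nu\omega_{\lambda+\nu}$, where $\nu$ runs over the
weights of $V$ and is added to $\lambda_i$. Taylor's formula then
gives~(\ref{eq:packet}) with
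$\eta=\chi_V(\ee(\operatorname{grad}_iS(u^r)))$.

Let $a_1,\dots,a_n$ list the elements of $I_\pm$ and these differences
$y-\eta$, using longitudes only for packets. Put
$$
Q=e\bar e+\sum_ia_i\bar a_i .
$$
A zero of its limiting symbol on $G_c^{2g}$ would be a non-abelian
representation of $\Gamma$ of the excluded kind. By Lemma~\ref{lem:inv},
$Q^{-1}$ is bounded.

Let $\cB$ be the algebra generated by $\cA$, $Q^{-1}$ and the convergent
scalar sequences. It consists of bounded sequences of operators. It is
commutative modulo $h$, since $[Q^{-1},b]=-Q^{-1}[Q,b]Q^{-1}$. The ideal
$\sum(a_i)$ contains $ef$, hence $fQ$, hence $f$. By~(\ref{eq:pow}),
$(f)^{2nN}\subset\sum(a_i)^{2N}$.

Each $a_i$ either kills $\omega$, or kills $\omega_\xi$, or
satisfies~(\ref{eq:packet}). In every case the first formula
in~(\ref{eq:pow}) gives $\omega_\xi(b\omega)=O(r^{C_0-N})$ for
$b\in(a_i)^{2N}$.
\end{proof}

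\section{Reduction of the theorem to an exact identity}

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:small} and the
next two statements. For $s\in\cS$ and $w\in W'$, let $s_w$ be the result
of substituting $wx$ for $x$ in the coefficients of $s$.

\begin{prop}\label{prop:exact}
There is $s\in\cS$ such that for all $w\in W'$
$$
Z_\lambda(s_w)=\epsilon_w(\lambda),\qquad
s(\phi_{wx})=\begin{cases}\nabla_\g(x)&\text{if }w=1,\\
0&\text{if }w\ne1.\end{cases}
$$
After clearing denominators, the first identity holds in $\kk$ for all
dominant $\lambda$.
\end{prop}

The proof is in Section~7.

\begin{prop}\label{prop:gevrey}
Suppose that no non-abelian homomorphism $\Gamma\to G_c$ has meridians
$u^0\in\Omega$. Then there are functions $c_{wk}(x)$, holomorphic on a
common neighborhood of $\ee(u^0)$, and a constant $C$ such that
$$
\Bigl|Z_\lambda-\sum_w\epsilon_w(\lambda)\sum_{k<N}c_{wk}(x)h^k\Bigr|
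\le C^{N+1}N!\,r^{-N}
$$
for all $N$, all $r\ge C$, and all $u$ in a neighborhood of $u^0$.
\end{prop}

We derive this from Proposition~\ref{prop:exact} in Section~6.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The elements $s_w$ span~(\ref{eq:abpart}). Apply Lemma~\ref{lem:expand} to
the empty skein $1$, and average over $W'$, which preserves $\cN_N$. We get
a series $\Phi$ with
\begin{equation}\label{eq:one}
1-\sum_w\sum_{k<N}\Phi_k(wx)h^ks_w\in\cN_N\qquad\text{for all }N .
\end{equation}
The case $N=1$ gives $\Phi_0=1/\nabla_\g$. The value of $Z_\lambda$ on the
element~(\ref{eq:one}) is $R_N(\lambda)$.

(ii) A partition of unity at scale $r^{-1/2}$ splits $\psi\,\ee(-rS)$ into
polynomially many pieces. For each $r$ take the piece contributing most to
the sum. Every subsequence has a further subsequence along which these
pieces form an admissible packet. By Proposition~\ref{prop:small} the sum
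is $O(r^{C_1-N})$, with $C_1$ independent of $N$. Since
$R_N-R_{N'}=O(r^{-N})$ on $\operatorname{supp}\psi$ for $N'>N$, the claim
follows by taking $N'$ large.

(i) By Lemma~\ref{lem:ab} and the compactness of $\Hom(\Gamma,G_c)$, the
hypothesis holds on a neighborhood of any $u^0\in\Omega_0$. The previous
argument, applied to single colors, gives $R_N=O(r^{-N})$ uniformly near
$u^0$.

It remains to identify this expansion with that of
Proposition~\ref{prop:gevrey}. Each $\epsilon_w$ equals $\pm\ee(rP(u))$ for
a quadratic form $P$. Collect the terms with the same $P$. At the lowest
order where the two expansions differ, we would have
$\sum_P\ee(rP(u))c_P(u)\to0$ uniformly, with continuous $c_P$ not all zero.
Let $u$ tend to a point $u^1$, pass to a subsequence on which
$\ee(rP(u))\to\zeta_P$, and shift $\lambda$ by a fixed tuple of weights
$\nu$. This gives
$$
\sum_P\zeta_Pc_P(u^1)\,\ee\bigl((\nu,\operatorname{grad}P(u^1))\bigr)=0 .
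$$
For a dense set of $u^1$ these characters of $\nu$ are distinct, so all
$c_P$ vanish. Hence the truncations of the two expansions are equal.
Compactness of $\Omega_0$ gives (i).

(iii) Use $\delta_0$ in place of $\delta$. The element $1$
spans~(\ref{eq:abpart}), so Lemma~\ref{lem:expand} attaches to each
$a\in\cA$ a series $c_a\in\C[T][1/\delta_0][[h]]$. Only the trivial
representation has meridian $0$, and $\delta_0(1)\ne0$. So single colors
with $u^0$ near $0$ are admissible, and for them
$Z_\lambda(a)\sim c_aZ_\lambda$ to all orders.

Write $ps=\sum p_ja_j$ with $a_j\in\cA$ and $p,p_j\in O[T]$, $p\ne0$. Put
$c=\sum p_jc_{a_j}$. Then $cZ_\lambda\sim p$. Taking $u^0$ in an open subset
of the alcove gives $c\Phi=p$. By~\cite{BNG} there is
$\hat J\in\C[[\log x,h]]$ with $Z_\lambda=d(x)\hat J$ at
$x=q^{\lambda+\rho}$ for every $\lambda$. Taking $\lambda$ constant, so
that $u^0=0$, gives $c\,d\,\hat J=p$ at each of these points, and therefore
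identically. Hence $\Phi=d\,\hat J$.
\end{proof}

\begin{rem}\label{rem:sharp}
Take $\g=sl_2$ and the $(2,4)$ torus link, with colors of dimensions $a$
and $b$. Then
$$
Z_\lambda=\sum_c(q^{c/2}-q^{-c/2})\,q^{(c^2-a^2-b^2+1)/2},
$$
where $a+b+c$ is odd and $|a-b|<c<\min(a+b,2r-a-b)$. The two ends of the
range give the two terms of the theorem. If $r/2$ lies inside the range,
stationary phase gives one more term, of order $\sqrt r$ and with phase
$(-1)^{a+b}q^{-(a^2+b^2)/2}$. This happens exactly when a non-abelian
representation exists, namely one sending the product of the two meridians
to a traceless matrix. So for this link (i) describes the exact range of
the formula. The extra term also survives averaging against its own phase,
so the hypothesis of (ii) is needed too.
\end{rem}

\section{Proof of Proposition~\ref{prop:gevrey}}

Take as coefficients the germs of holomorphic functions of $(x,h)$ at
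$(\ee(u^0),0)$. Put $Q=e\bar e+\sum a\bar a$, summed over
$a\in I_+'\cup I_-$, where the conjugate of $\chi_V(x_i)$ is
$\chi_V(x_i^{-1})$. Apply Lemma~\ref{lem:inv} to arbitrary sequences with
$u\to u^0$. It shows that $Q^{-1}$ exists and is uniformly bounded for
large $r$ and $u$ near $u^0$.

Let $b_0=Q^{-1}$, and let $b_1,\dots,b_n$ generate $\cA$. A {\em polynomial}
will mean a noncommutative polynomial in the $b_i$. For a polynomial $p$ put
$Z_\lambda(p)=\omega_\lambda(p\omega)$.

In the algebra of operators generated by the $b_i$ we have
$f\equiv fe\bar eQ^{-1}\equiv0$ modulo $\cJ$. In~(\ref{eq:abpart}) the $s_w$
are unit multiples of the minimal idempotents. So there are identities of
operators
\begin{equation}\label{eq:rel}
1=\sum_wc_ws_w+p_0,\qquad b_is_w=c'_{iw}s_w+p_{iw},
\end{equation}
in which $p_0$ and the $p_{iw}$ have the form
$\sum_{a\in I_+'}ap_a+\sum_{a\in I_-}p_aa+hp'$ with polynomials $p_a,p'$.
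For $a\in I_+'$ we also fix an expression of each $[b_i,a]$ as $h$ times a
polynomial.

Only finitely many germs occur, so they are all bounded on one polydisc.
Choose $A$ larger than the operator norms of the $b_i$ and than every
$2\sup|c'_{iw}|$. Give a word of length $l$ with coefficient $c$ the norm
$A^l\sup|c|$, and give a polynomial the sum of the norms of its terms. Then
$|Z_\lambda(p)|\le r^{C_0}\|p\|$, after enlarging the integer $C_0$ if
necessary.

Repeated use of~(\ref{eq:rel}) gives
\begin{align*}
b_{i_1}\cdots b_{i_l}={}&\sum_wc_wc'_{i_1w}\cdots c'_{i_lw}\,s_w
+b_{i_1}\cdots b_{i_l}\,p_0\\
&+\sum_w\sum_{j=1}^lc_wc'_{i_{j+1}w}\cdots c'_{i_lw}\,
b_{i_1}\cdots b_{i_{j-1}}\,p_{i_jw}.
\end{align*}
Apply $Z_\lambda$. Terms ending in an element of $I_-$ vanish. An element
of $I_+'$ can be commuted to the left end, where it vanishes. This leaves
at most $l$ terms, each divisible by $h$.

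We thus obtain linear maps $\kappa_w$ and $\partial$ such that
$$
Z_\lambda(p)=\sum_w\kappa_w(p)\,\epsilon_w(\lambda)+hZ_\lambda(\partial p).
$$
By the choice of $A$, the sum over $j$ is dominated by a geometric series.
So for $p$ of degree at most $l$,
$$
\sup|\kappa_w(p)|\le C\|p\|,\qquad \|\partial p\|\le C(l+1)\|p\|,\qquad
\deg\partial p\le l+C .
$$
It follows that $\|\partial^k1\|\le C^kk!$, with a larger $C$, and that
$$
Z_\lambda=\sum_w\epsilon_w(\lambda)\sum_{k<N}h^k\kappa_w(\partial^k1)
+h^NZ_\lambda(\partial^N1).
$$
Expand each $\kappa_w(\partial^k1)$ in powers of $h$ and collect terms. By
Cauchy's inequalities the resulting coefficients satisfy
$|c_{wk}|\le C^{k+1}k!$, and the total error after order $N-1$ is at most
$C^{N+1}N!\,r^{C_0-N}$. Replacing $N$ by $N+C_0$ and using the bound on the
$c_{wk}$ removes the factor $r^{C_0}$. \qed

\section{The Alexander skein}

It remains to prove Proposition~\ref{prop:exact}. Present $L$ as the
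closure of a braid $\beta$ on $b$ strands, with the last position belonging
to the $m$-th component.

Color $b$ vertical strands by modules from category $\mathcal O$ with
integral weights, and let $M$ be their tensor product. Consider a ribbon
graph in the complement of the strands, with one free end at the bottom
right, colored by $X$. It defines a morphism $\Theta:M\otimes X\to M$. For
$\xi\in X$, the operator $\Theta(\,\cdot\otimes\xi)$ is the action of an
element of $U^{\otimes b}$. These elements span an $O$-algebra $\cL_b$,
graded by the weight $|a|$. It is the image of the quantum graph algebra
of the punctured disc under Alekseev's embedding. We use the following
known facts~\cite{BR,JL}.
\begin{itemize}
\item[(L1)] $\cL_b$ is free over $O$, and the symbol identifies
$\cL_b/h\cL_b$ with $\C[G^b]$.
\item[(L2)] $\cL_1$ consists of the elements $(c\otimes1)(RR_{21})$, where
$c$ is a matrix coefficient. It is Noetherian
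\cite[II, Theorem~1.1]{BR}. Inverting $h$ and the normal elements
$K_{-2\mu}$, $\mu$ dominant, gives the algebra $U'$ generated by the
$E_i$, $K_iF_i$ and $K_{2\nu}$.
\item[(L3)] The two ways of carrying the free end across the last strand
give embeddings $j_\pm:\cL_{b-1}\to\cL_b$. The algebra $\cL_b$ is the braided
tensor product of $j_+\cL_{b-1}$ and the copy of $\cL_1$ on the last
strand. In particular, multiplication in either order identifies it with
their tensor product over $O$.
\end{itemize}
Here $j_+$ uses the braiding of the last module with $X$, and $j_-$ uses
the opposite crossing.

Write $M=M'\otimes M''$, where the last module $M''$ has a one-dimensional
top weight space, of weight $\mu$ and spanned by $v$. Let $\iota:M'\to M$
and $\pr:M\to M'$ be the inclusion of $M'\otimes v$ and the projection onto
it. By~(\ref{eq:R}),
\begin{equation}\label{eq:jpm}
j_+(a)\,\iota=q^{(\mu,|a|)/2}\,\iota\,a,\qquad
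\pr j_-(a)=q^{-(\mu,|a|)/2}\,a\pr .
\end{equation}

Let $\one$ be the generator of the universal Verma module $U/\sum UE_i$, on
which the $K_\nu$ also act from the right. Put
$$
\cV_b=\cL_b\,\one^{\otimes b},\qquad
\cE=\cL_b\,(1\otimes\one)\subset U^{\otimes(b-1)}\otimes U\one .
$$

\begin{lemma}\label{lem:verma}
(i) $\cV_b/h\cV_b=\C[B^b]$, and $\cV_b$ contains all the elements
$K_{2\nu_1}\one\otimes\dots\otimes K_{2\nu_b}\one$.

(ii) Right multiplication through $j_+$ makes $\cE$ a flat
$\cL_{b-1}$-module. As left $\cL_b$-modules,
$\cE\otimes_{\cL_{b-1}}\cV_{b-1}=\cV_b$ and
$\cE=\cL_b\otimes_{\cL_1}\cV_1$.

(iii) $\cV_b$ has a finite resolution by finitely generated graded
projective $\cL_b$-modules. If $M$ is a tensor product of dual Verma
modules, then $\Ext^*_{\cL_b}(\cV_b,M)$ is the top weight line of $M$,
placed in degree $0$.
\end{lemma}

\begin{proof}
First let $b=1$. By~(\ref{eq:R}),
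\begin{equation}\label{eq:normal}
(c\otimes1)(RR_{21})\,\one=(c\otimes1)(R\,q^{H\otimes H/2})\,\one .
\end{equation}
This vanishes exactly when $c$ vanishes on the subalgebra generated by the
$E_i$ and $K_\nu$. The reductions of such $c$ vanish on $B$. They generate
its ideal, because $B$ is the stabilizer of the top line of $V_\rho$.
Diagonal coefficients give the elements $K_{2\nu}\one$. This proves (i).

It follows that $\cV_1[1/h]=U'\one=U'\otimes_{U^+}\kk$. The algebra $U^+$ is
an iterated Ore extension~\cite{DP}, so it has finite global dimension. The
algebra $U'$ is free over $U^+$ and flat over $\cL_1$. Hence $\cV_1[1/h]$
has finite flat dimension over $\cL_1$. Also $\C[B]$ has finite flat
dimension over the regular ring $\C[G]$.

Resolve $\cV_1$ by finitely generated graded free modules. A high syzygy
has no $h$-torsion, is flat modulo $h$, and is flat after inverting $h$. It
is therefore flat, and so projective. Finally,
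$\Ext^*_{\cL_1}(\cV_1,M)=\Ext^*_{U^+}(\kk,M)$, and a dual Verma module is
the graded dual of a free $U^+$-module of rank one. This proves (iii) for
$b=1$.

Now let $b$ be arbitrary. We have
$j_+(a)(1\otimes\one)=a\otimes\one K_{|a|}$. So by (L3) the map
$n\otimes a\mapsto a\otimes nK_{|a|}$ identifies $\cV_1\otimes_O\cL_{b-1}$
with $\cE$, and likewise $\cV_1\otimes_O\cV_{b-1}$ with $\cV_b$. This gives
(i) by induction, as well as the flatness and the first equality in (ii).

For $n\in\cV_1$, the element $j_+(a)(1\otimes n)$ equals $a\otimes K_{|a|}n$
plus terms of higher weight in the last factor. So the surjection from
$\cL_b\otimes_{\cL_1}\cV_1=j_+\cL_{b-1}\otimes_O\cV_1$ onto $\cE$ is
injective. This completes (ii).

Since $\cL_b$ is free over $\cL_1$, the left module $\cE$ has a finite
resolution of the required kind, and
$\Ext^*_{\cL_b}(\cE,M)=M'\otimes v$ in degree $0$. By~(\ref{eq:jpm}) this
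$\cL_{b-1}$-module is isomorphic to $M'$. Now (iii) follows by induction
from the first equality in (ii) and the flatness of $\cE$.
\end{proof}

The formula $\tau(a)=\beta^{-1}a\beta$ defines an automorphism of $\cL_b$.
Let $\gamma_1,\dots,\gamma_{b-1}$ be the standard loops carried past the
last strand as in $j_-$, and let $\gamma_b$ encircle the last strand.
Modulo $h$, the automorphism $\tau$ is induced by an Artin automorphism
$\gamma_i\mapsto\gamma_i'$. The relations $\gamma_i'=\gamma_i$ for $i<b$
present $\Gamma$. So the abelianized Fox minor
$$
D(t_1,\dots,t_m)=
\det\bigl(1-(\partial\gamma_i'/\partial\gamma_j)_{i,j<b}\bigr)
$$
equals $(t_m-1)\Delta$ if $m>1$ and $\Delta$ if $m=1$, up to a sign and a
monomial.

Let $n_i$ be the writhe of the $i$-th component and $b_i$ the number of its
positions among the first $b-1$. Put $k_i=n_i+b_i+\sum_{j\ne i}l_{ij}$.
Since $\Delta(t^{-1})$ and $\Delta(t)$ differ by a unit, we can normalize
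$\nabla$ by
\begin{equation}\label{eq:nabla}
(t_m^{1/2}-t_m^{-1/2})\,\nabla(t)=D(t^{-1})\prod_it_i^{k_i/2}.
\end{equation}

\begin{lemma}\label{lem:lef}
For every $p\in O[T^m]$ there are finitely many signs $\sigma_j$, weights
$\nu_j$ and elements $a_j\in\cL_b$ of weight zero with the following two
properties.

(i) Color the components by dual Verma modules with top weights
$\mu=(\mu_1,\dots,\mu_m)$. Let $\beta(\mu)$ be the scalar by which $\beta$
acts on the top line of $M$. Then
$$
\sum_j\sigma_j\Tr\bigl(\pr\beta a_j\iota\mid M'_{\nu+\nu_j}\bigr)=
\begin{cases}\beta(\mu)\,p(q^\mu)&\text{if $\nu$ is the top weight of $M'$,}\\
0&\text{otherwise.}\end{cases}
$$

(ii) For $y\in T^m$ the symbols satisfy
$\sum_j\sigma_ja_j(\phi_y)=p(y)|_{h=0}\prod_{\alpha>0}D(y^{-\alpha})$.
\end{lemma}

\begin{proof}
The annihilator of $\one^{\otimes b}$ consists of the elements that kill
every product of highest weight vectors. It is preserved by $\tau$, since a
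braid sends such a product to a nonzero multiple of another one.

Moreover, $j_-$ maps the annihilator of $\one^{\otimes(b-1)}$ into it.
Indeed, let $v'$ be a product of highest weight vectors and suppose that
$\Theta(v'\otimes\xi)=0$. The crossing in $j_-$ acts on $\xi$ by elements
$E\in U^+$, and $\Theta(v'\otimes E\xi)=E\,\Theta(v'\otimes\xi)=0$.

Choose one strand of each component, and read $p$ as a polynomial in the
elements $K_{2\nu}$ on these strands. By the above, there is a map
$\cV_{b-1}\to\cV_b$, semilinear over $\tau j_-$, that sends
$\one^{\otimes(b-1)}$ to $p\one^{\otimes b}$. Let $P$ be a resolution of
$\cV_{b-1}$ as in Lemma~\ref{lem:verma}(iii). Then
$\cE\otimes_{\cL_{b-1}}P$ resolves $\cV_b$. Our map therefore lifts to a
chain map of weight zero,
$$
\Lambda:P\to\cE\otimes_{\cL_{b-1}}P,\qquad
\Lambda(az)=\tau j_-(a)\,\Lambda(z).
$$

Choose homogeneous dual bases $z_j,z_j^*$ of the terms of $P$, so that
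$z=\sum z_j^*(z)z_j$. Let $\nu_j=|z_j|$, and let $\sigma_j=\pm1$ according
to the parity of the homological degree of $z_j$. Choose $a_j$ of weight
zero with
$$
a_j(1\otimes\one)=
\bigl((1\otimes z_j^*)\Lambda(z_j)\bigr)\,(1\otimes K_{2\nu_j}).
$$
The right side lies in $\cE$ by Lemma~\ref{lem:verma}(i).

(i) Elements of $\cE$ act as maps $M'\to M$. For
$F\in\Hom_{\cL_{b-1}}(P,M')$ and $\varepsilon\in\cE$ define
$$
\tilde F(\varepsilon\otimes z)=q^{(\mu_m,|z|)/2}\,\varepsilon(F(z)),\qquad
(\Lambda^*F)(z)=q^{(\mu_m,|z|)/2}\pr\beta\,\tilde F(\Lambda z).
$$
By~(\ref{eq:jpm}), $\tilde F$ is well defined and $\Lambda^*F$ is
$\cL_{b-1}$-linear. So $\Lambda^*$ is an endomorphism of the complex
$\Hom_{\cL_{b-1}}(P,M')$.

The part of this complex of weight $\nu$ is finite-dimensional. Computed in
the dual bases, the supertrace of $\Lambda^*$ on it is the left side of
(i). By Lemma~\ref{lem:verma}(iii) the cohomology of the complex is the top
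line of $M'$, on which $\Lambda^*$ acts by $\beta(\mu)p(q^\mu)$. The Hopf
trace formula gives (i).

(ii) Define $\res_\pm:\cL_b\to\C[G^{b-1}]$ by setting $h=0$ and the
holonomy of $\gamma_b$ equal to $y_m$, in the coordinates for which
$\res_\pm j_\pm$ is the symbol map. Both maps factor through $\cE$. They are
the limits of $q^{\mp(\mu_m,|a|)/2}\pr a\,\iota$ as $h\to0$ with
$q^{\mu_m}=y_m$. Hence $\res_-(a)=y_m^{|a|}\res_+(a)$.

It follows that $z\mapsto y_m^{|z|}(\res_+\otimes1)\Lambda(z)$ is an
endomorphism of the resolution $P/hP$ of $\C[B^{b-1}]$, semilinear over
$\Psi^*=\res_-\tau j_-$. The map $\Psi:G^{b-1}\to G^{b-1}$ appends $y_m$,
applies the Artin automorphism, and forgets the last entry. It preserves
$B^{b-1}$ and fixes the point given by $\phi_y$.

The supertrace of our endomorphism on the fiber of $P/hP$ at this point is
$\sum\sigma_ja_j(\phi_y)$. It can be computed on any resolution over the
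local ring. On the Koszul resolution it equals $p(y)\det(1-d\Psi)$, where
the determinant is taken on the normal space
$\bigoplus_{\alpha>0}\g_{-\alpha}^{\,b-1}$ to $B^{b-1}$. On the summand of
$\alpha$, the differential $d\Psi$ is the Fox matrix at $t=y^{-\alpha}$.
This gives (ii).
\end{proof}

Now color $L$ by the finite-dimensional modules $V_{\lambda_i}$. For
$a\in\cL_b$ of weight zero put
$$
\Tr_\lambda(a)=\Tr\bigl(K_{-2\rho}\pr\beta a\iota\mid M'\bigr)
\prod_iq^{-n_i(\lambda_i,\lambda_i+2\rho)/2}.
$$
The last factor corrects the framing. The next lemma expresses this trace
through closed graphs.

\begin{lemma}\label{lem:close}
There is $\tilde a\in\cS$, with coefficients independent of
$x_1,\dots,x_{m-1}$, such that $Z_\lambda(\tilde a)=d(x_m)\Tr_\lambda(a)$
and $\tilde a(\phi_{wx})=a(\phi_{wx})$ for all $w\in W'$.
\end{lemma}

\begin{proof}
We may assume that $a=\Theta(\,\cdot\otimes\xi)$, with $\xi$ in the zero
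weight space $X_0$. Write $V=V_{\lambda_m}$. Close the first $b-1$ strands
of $\beta\Theta$ on the left and correct the framing. This gives a morphism
$\bar\Theta:V\otimes X\to V$ with
$\Tr_\lambda(a)=v^*\bar\Theta(v\otimes\xi)$.

Let $Y:V\to V\otimes X$ be a graph made of a loop around the open strand
and a coupon. Its symbol is an equivariant polynomial map $G\to X/hX$, and
by the Peter-Weyl theorem every such map occurs. The composite
$\bar\Theta Y$ is the scalar $Z_\lambda(a_Y)/d(x_m)$, where $a_Y$ is the
closed graph formed by $\Theta$ and $Y$.

By~(\ref{eq:normal}), $Yv$ is a combination, with coefficients in $O[T]$
evaluated at $x_m$, of vectors $Fv\otimes\xi'$, where $F$ is a monomial in
the $K_iF_i$. The terms with $F\ne1$ are divisible by $h$. Since
$v^*\bar\Theta$ kills the image of $K_iF_i$, we have
$$
v^*\bar\Theta(K_iF_iv'\otimes\xi')=
-v^*\bar\Theta(v'\otimes K_iF_iK_i^{-1}\xi').
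$$
Hence $\bar\Theta Y=v^*\bar\Theta(v\otimes\xi_Y)$ for some
$\xi_Y\in X_0\otimes O[T]$ that reduces modulo $h$ to the symbol $Y(x_m)$.

The conjugacy class of a regular $x_m$ is closed and equals $G/T$. So the
values $Y(x_m)$ fill $X_0/hX_0$. By Nakayama's lemma, $\xi=\sum c_Y\xi_Y$
with $c_Y\in\cC$ depending only on $x_m$ and $q$. Take
$\tilde a=\sum c_Ya_Y$. The first claim follows by linearity. The second
follows because $\phi_{wx}(\gamma_b)=x_m$ and
$\sum c_YY(x_m)\equiv\xi$ modulo $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
The traces in Lemma~\ref{lem:lef}(i) make sense for any colors from
category $\mathcal O$. For $i<m$ they are additive on short exact sequences
in the color of the $i$-th component. To see this, filter by the number of
tensor factors that lie in the submodule. On the associated graded space
each strand of the component is labeled ``submodule'' or ``quotient'', and
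$\beta$ permutes the labels cyclically. So only the two constant labelings
contribute.

For the $m$-th component apply the same argument to the inclusion of
$V_{\lambda_m}$ in its dual Verma module. The last strand has the label
``submodule'', so the two colors give the same traces.

By the Weyl character formula, the traces for the colors $V_{\lambda_i}$
are therefore alternating sums, over $w\in W'$, of those for the dual Verma
modules with $\mu_i=w_i(\lambda_i+\rho)-\rho$. Multiply
Lemma~\ref{lem:lef}(i) by $q^{-(\rho,\nu)}$, take this alternating sum, and
then sum over $\nu$. We have
$$
\beta(\mu)=q^{\sum_in_i(\mu_i,\mu_i)/2+\sum_{i<j}l_{ij}(\mu_i,\mu_j)},
\qquad(\lambda_i,\lambda_i+2\rho)=(\mu_i,\mu_i+2\rho).
$$
So $a=\sum\sigma_jq^{(\rho,\nu_j)}a_j$ satisfies
$$
\Tr_\lambda(a)=q^{c}\sum_{w\in W'}\epsilon_w(\lambda)\,p(q^{-\rho}wx)
\prod_i(w_ix_i)^{-k_i\rho},
$$
where $c$ depends only on $\beta$ and $\g$.

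Given $p'\in\C[T^m]$, choose $p$ so that
$q^cp(q^{-\rho}x)\prod x_i^{-k_i\rho}=p'(x)$, and put
$s[p']=\tilde a/d(x_m)$. Lemmas~\ref{lem:lef}(ii) and~\ref{lem:close},
together with~(\ref{eq:nabla}), give
$$
Z_\lambda(s[p'])=\sum_{w\in W'}\epsilon_w(\lambda)\,p'(wx),\qquad
s[p'](\phi_{wx})=p'(wx)\,\nabla_\g(wx).
$$
The points $wx$ are distinct when $\delta(x)\ne0$. By the Chinese remainder
theorem there are $p'_l\in\C[T^m]$ and $c_l\in\C[T^m][1/\delta]$ such that
$\sum_lc_l(x)p'_l(wx)$ is $1$ for $w=1$ and $0$ for all other $w\in W'$.
The coefficients of $s[p'_l]$ are fixed by $W'$. Hence
$s=\sum_lc_l\,s[p'_l]$ has the required properties.
\end{proof}

\begin{rem}
The weight spaces of $M'$ are bosonic, while the Koszul complex in
Lemma~\ref{lem:lef} is fermionic. For $sl_2$ this complex is the exterior
algebra that computes a Burau minor, as in the $gl(1|1)$ model of the
Alexander polynomial. In this sense Lemma~\ref{lem:lef} is a version, for
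generic $q$, of the supersymmetry observed on weight systems in~\cite{V}.
\end{rem}

\end{document}
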